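\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\H{\mathcal{H}^1}
\def\A{\mathcal{A}}
\def\E{\mathbf{e}}
\def\Div{\textup{div}\,}
\def\Tr{\textup{Tr}\,}
\def\dist{\textup{dist}}

\title[Regularity of non-interpenetrating cracks]{Partial regularity of planar brittle cracks under a constraint of non-interpenetration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider planar minimizers of Griffith's energy among displacements for which the lips of the crack do not cross. Outside a closed set of zero length, the crack is shown to be a $C^{1,1}$ curve. The displacement is $C^{1,\beta}$ up to both lips for every $\beta<1$, and the conditions of frictionless contact hold pointwise with a Lipschitz pressure. No assumption is made on the topology of the crack, and the displacement is not assumed to be bounded.
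\end{abstract}
\maketitle

\section{Introduction}

In the variational theory of brittle fracture \cite{FM,BFM}, the crack is an unknown. It is selected, together with the displacement, by minimizing the sum of an elastic energy and a surface energy. A basic question is whether the objects so produced are cracks in the sense of classical mechanics, that is, regular surfaces on which boundary conditions hold.

Let $\Omega\subset\R^2$ be bounded and open. The elastic energy density is $W(\xi)=\frac12\C\xi:\xi$, where the constant tensor $\C$ is symmetric and positive definite on symmetric matrices. In the strong formulation of the problem the crack is a closed set, off which the displacement is differentiable. In the weak formulation one minimizes
\begin{equation}\label{energy}
E(u)=\int_\Omega W(\E(u))\,dx+G_c\H(J_u)
\end{equation}
over the space $GSBD^2(\Omega)$ of \cite{DM}. Here $\E(u)\in L^2$ is the approximate symmetric gradient, and the jump set $J_u$ is a rectifiable set of finite length, with normal $\nu$. The jump of $u$ is $[u]=u^+-u^-$, where $\nu$ points to the $+$ side.

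Much is now known about \eqref{energy}. Minimizers exist \cite{CC} and their jump set is essentially closed \cite{CFI,CCI}. In the plane, the crack is a $C^{1,\alpha}$ curve near almost every point. This was proved for connected cracks in \cite{BIL} and in general by {\sc Friedrich, Labourie} and {\sc Stinson} \cite{FLS}; see \cite{Lab,LLN} for recent developments. These results are the elastic counterparts of the regularity theory for the Mumford--Shah functional \cite{DCL,Bo,Da,AFP}.

All of them concern a model in which the two lips may pass through each other. To forbid this, one requires $[u]\cdot\nu\ge0$ on $J_u$. {\sc Chambolle, Conti} and {\sc Francfort} \cite{CCF} proved that, in the plane and under an $L^\infty$ bound, the constrained energy is the $\Gamma$-limit of the phase field model of \cite{AMM}; see also \cite{CSS,ADF}. They noted that no known approximation by displacements with a simple jump set preserves the constraint. When the crack is prescribed, one obtains a well studied problem of Signorini type \cite{KK}. When it is free, we know of no result on its differentiability. The difficulty is that the usual competitors are no longer admissible. One can neither cut the body along a short curve in order to glue two displacements, nor replace a piece of crack by a segment, without risking interpenetration.

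For $u\in SBD$, the constraint says that the singular part of the distribution $\Div u$ is nonnegative \cite{CCF}. We use it in this form, which makes sense for unbounded displacements and is closed under weak limits:
\[
\A(\Omega):=\big\{u\in GSBD^2(\Omega)\cap L^2(\Omega;\R^2)\,:\ \Div u\ge \Tr\E(u)\ \text{ in }\mathcal D'(\Omega)\big\}.
\]
Given $\kappa\ge0$ and a bounded continuous field $g$, we set, as in \cite{CFI},
\[
F(u):=E(u)+\frac\kappa2\int_\Omega|u-g|^2dx .
\]
We call $u\in\A(\Omega)$ a \emph{local minimizer} if $F(u)\le F(v)$ for all $v\in\A(\Omega)$ with $\{u\ne v\}\subset\subset\Omega$. Its \emph{crack} $\Gamma$ is the support in $\Omega$ of the restriction of $\H$ to $J_u$, and its stress is $\sigma:=\C\E(u)$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $u$ be a local minimizer. Then $\H(\Gamma\triangle J_u)=0$, and in $\Omega\setminus\Gamma$ the field $u$ is $C^1$ and solves $\Div\sigma=\kappa(u-g)$. Moreover, there is a relatively closed set $\Sigma\subset\Gamma$ with $\H(\Sigma)=0$ such that, in a neighborhood of each point of $\Gamma\setminus\Sigma$:
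\begin{itemize}
\item[(i)] $\Gamma$ is the graph of a $C^{1,1}$ function;
\item[(ii)] $u$ is $C^{1,\beta}$ up to $\Gamma$ from either side for every $\beta<1$, and $[u]\neq0$;
\item[(iii)] there is a Lipschitz function $P$ on $\Gamma$ such that
\[
\sigma^\pm\nu=-P\nu,\qquad P\ge0,\qquad [u]\cdot\nu\ge0,\qquad P\,[u]\cdot\nu=0 .
\]
\end{itemize}
\end{theorem}

For $\kappa>0$ minimizers exist, with or without Dirichlet conditions (Subsection~\ref{sec:exist}). This leads to an approximation result that respects the constraint.

\begin{corollary}\label{cor}
For every $u\in\A(\Omega)$ there are $u_k\in\A(\Omega)$, each with an essentially closed jump set satisfying \textup{(i)} and \textup{(ii)} outside a closed $\H$-null set, such that $u_k\to u$ and $\E(u_k)\to\E(u)$ in $L^2$, and $\H(J_{u_k})\to\H(J_u)$.
\end{corollary}

\begin{remark}
On a prescribed contact surface, the displacement is in general no better than $C^{1,1/2}$, and the pressure vanishes like a square root at the edge of the contact zone; see \cite{Ki}. A minimizing crack removes this singularity by changing its shape. If it is the graph of $\varphi$, we obtain in Section~\ref{sec:contact} the law
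\[
G_c\frac{\varphi'}{\sqrt{1+\varphi'^2}}+P\,[u_1]=T ,
\]
where $T$ is Lipschitz. A closed and sliding crack therefore tilts under pressure, and so acts as an elastic foundation.
\end{remark}

\begin{remark}
The competitors used below belong to $SBD$ whenever $u$ does. Hence Theorem~\ref{th:main} also applies to local minimizers of the constrained $SBD$ energy of \cite{CCF}. We do not treat an active $L^\infty$ bound, regularity at $\partial\Omega$, or higher dimensions. We also obtain no estimate on $\Sigma$ beyond $\H(\Sigma)=0$.
\end{remark}

The paper is organized as follows. Section~\ref{sec:closed} shows that the crack is closed, by adapting the scheme of \cite{DCL,CFI}. Section~\ref{sec:flat} is the core of the proof and shows that the crack is $C^{1,1/8}$ near almost every point. Section~\ref{sec:contact} derives the contact law and, from it, the full regularity. The Appendix contains a lemma on flat sets.

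From now on $G_c=1$. The letter $C$ denotes constants that depend only on the ellipticity bounds of $\C$, on $\kappa$ and on $\|g\|_\infty$, unless otherwise stated. A \emph{rigid motion} is an affine map $a$ with $\E(a)=0$.

\section{A first, partial result: the crack is closed}\label{sec:closed}

\subsection{Compactness and existence}\label{sec:exist}
Besides Korn's inequality and linear elliptic regularity, we use two results on $GSBD^2$.

\begin{proposition}[{\cite[Thm.~1.1]{CC}}]\label{th:CC}
Let $U$ be bounded and open, and let $u_k\in GSBD^2(U)$ have $\|\E(u_k)\|_{L^2}+\H(J_{u_k})$ bounded. Along a subsequence, the set $A=\{|u_k|\to\infty\}$ has finite perimeter in $U$, and there is $u\in GSBD^2(U)$ such that $u_k\to u$ a.e.\ in $U\setminus A$, $\E(u_k)\rightharpoonup\E(u)$ in $L^2(U\setminus A)$, and
\[
\H\big(J_u\cup(\partial^*A\cap U)\big)\le\liminf_k\H(J_{u_k}).
\]
\end{proposition}

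\begin{proposition}[\cite{CCS}]\label{th:CCS}
Let $B$ be a disc and $u\in GSBD^2(B)$. There are $v\in H^1(B;\R^2)$ and a set $\omega\subset B$ such that $u=v$ on $B\setminus\omega$ and
\[
\H(\partial^*\omega)\le C\H(J_u),\qquad|\omega|\le C\H(J_u)^2,\qquad\|\E(v)\|_{L^2}\le C\|\E(u)\|_{L^2}.
\]
\end{proposition}

Let $\kappa>0$. A sequence in $\A(\Omega)$ with $F$ bounded is bounded in $L^2$, so $|A|=0$ in Proposition~\ref{th:CC}. The inequality defining $\A(\Omega)$ passes to the weak limit, and $F$ has a minimizer. The same argument applies on a larger set $\Omega'\supset\supset\Omega$, with $u$ equal on $\Omega'\setminus\Omega$ to a given $H^1(\Omega')$ field.

Corollary~\ref{cor} follows from Theorem~\ref{th:main} by the penalization device of \cite{BCP}. Choose bounded continuous $g_k$ with $k\|u-g_k\|_{L^2}^2\to0$, and let $u_k$ minimize $F$ with $\kappa=k$ and $g=g_k$. Then $u_k\to u$ in $L^2$ and $\limsup E(u_k)\le E(u)$. Both terms of $E$ are lower semicontinuous, so both converge. The strains then converge strongly.

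\subsection{A lower density bound}
From now on $u$ is a local minimizer. For Borel sets $U\subset\Omega$ we put
\[
b(U):=\int_U\Big(W(\E(u))+\frac\kappa2|u|^2\Big)dx,\qquad m(U):=b(U)+\H(J_u\cap U).
\]
By Proposition~\ref{th:CCS}, $u\in H^1_{\rm loc}(\Omega\setminus\Gamma)$. Smooth variations are admissible, so $\Div\sigma=\kappa(u-g)$ in $\Omega\setminus\Gamma$. Thus $u\in W^{2,p}_{\rm loc}(\Omega\setminus\Gamma)$ for all $p<\infty$. Korn's inequality and interior estimates give the following fact. Let $U\subset\Omega\setminus\Gamma$ be open and convex, of diameter $s\le1$, and let $V\subset U$ be compact. Then there is a rigid motion $a$ with
\begin{equation}\label{interior}
\sup_V\big(|u-a|+s|\nabla u-\nabla a|\big)\le C\big(b(U)^{1/2}+s^2\big),
\end{equation}
where $C$ also depends on the pair $(U,V)$ up to similarity.

\begin{lemma}\label{lem:clear}
There are $\theta_0,r_0\in(0,1)$ with the following property. If $B_r(x)\subset\Omega$, $r\le r_0$ and $m(B_r(x))\le\theta_0r$, then $\Gamma\cap B_{r/2}(x)=\emptyset$.
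\end{lemma}

\begin{proof}
Let $r\le1$ and $m(B_r)\le\delta r$ with $\delta$ small, and set $M:=m(B_r)+r^2$. Take $v,\omega$ from Proposition~\ref{th:CCS} in $B_r$. There is a rigid motion $a$ with
\[
\int_{B_r}\big(|\nabla(v-a)|^2+r^{-2}|v-a|^2\big)dx\le CM .
\]
Since $|\omega|\le C\delta^2r^2$ and $u=v$ off $\omega$, we also have $\kappa\int_{B_r}|a|^2dx\le CM$.

We slice $\omega$ by circles. For $\rho\in(r/2,r)$ outside a set of measure $C\delta r$, we have $u=v$ a.e.\ on $\partial B_\rho$. Among these radii we pick a Lebesgue point $\rho$ of $t\mapsto\int_{\partial B_t}|u-v|$ such that
\[
\int_{\partial B_\rho}\big(|\nabla(v-a)|^2+r^{-2}|v-a|^2\big)d\H\le CM/r .
\]
Let $z$ minimize $\int_{B_\rho}(W(\E(z))+\frac\kappa2|z-g|^2)dx$ in $v+H^1_0(B_\rho)$. The boundary datum is controlled in $H^1(\partial B_\rho)\subset W^{2/3,3}(\partial B_\rho)$. Elliptic estimates for $z-a$ therefore give
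\begin{equation}\label{zest}
\big\||\E(z)|+\sqrt\kappa|z-g|\big\|_{L^3(B_\rho)}\le Cr^{-1/3}\sqrt M,\qquad
\sup_{B_{r/4}}\big(|\E(z)|^2+\kappa|z|^2\big)\le\frac{CM}{r^2}.
\end{equation}

Let $\tilde u$ equal $z$ in $B_\rho$ and $u$ elsewhere. In $B_r$ it is the sum of an $H^1$ field and of $y:=(u-v)\chi_{B_r\setminus B_\rho}$. By the choice of $\rho$,
\[
t^{-1}\int_{B_{\rho+t}\setminus B_\rho}|y|\,dx\to0\qquad\text{as }t\downarrow0 .
\]
By Fatou's lemma, this implies $\H(J_y\cap\partial B_\rho)=0$. Testing $\Div(u-v)\ge\Tr\E(u-v)$ with $\phi\min\{1,(|x|-\rho)^+/t\}$, where $\phi\ge0$, it also implies $y\in\A(B_r)$. Hence $\tilde u$ is a competitor. We expand the quadratic terms in $F(u)\le F(\tilde u)$ around $z$, and use the equation for $z$ tested with $v-z$:
\begin{multline*}
\int_{B_\rho}\Big(W(\E(u)-\E(z))+\frac\kappa2|u-z|^2\Big)dx+\H(J_u\cap B_\rho)\\
\le-\int_{\omega\cap B_\rho}\big(\C\E(z):\E(u-v)+\kappa(z-g)\cdot(u-v)\big)dx\le C\delta^{1/3}M .
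\end{multline*}
The last bound follows from \eqref{zest} and H\"older's inequality. Using \eqref{zest} again, for $t\le1/4$,
\[
m(B_{tr})\le C(t^2+\delta^{1/3})\big(m(B_r)+r^2\big).
\]

Fix $t$, then $\delta$, so that $C(t^2+\delta^{1/3})\le t^{3/2}$. If $r\le\delta$, then $m(B_{tr})\le\delta tr$. The estimate can thus be iterated, and $m(B_s)=o(s)$ as $s\to0$. With $r_0=\delta$ and $\theta_0=\delta/2$, this applies to $B_{r/2}(x')$ for every $x'\in B_{r/2}(x)$. So $J_u$ has zero density throughout $B_{r/2}(x)$, and is therefore $\H$-null there.
\end{proof}

At $\H$-a.e.\ point $x\notin J_u$ we have $m(B_r(x))=o(r)$; see \cite[Thm.~2.56]{AFP}. By Lemma~\ref{lem:clear}, $\H(\Gamma\setminus J_u)=0$. Also $\H(J_u\setminus\Gamma)=0$ by the definition of $\Gamma$. This proves the first assertion of Theorem~\ref{th:main}.

\section{The crack near a flat point}\label{sec:flat}

We would like to replace the crack by a chord, as is done for the Mumford--Shah functional \cite{Bo,Da}. As in \cite{Da,FLS}, we keep track of the size of the jump, which prevents the crack from having large holes. The constraint raises two further problems.

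First, we may not add any cut at the ends of the chord. We therefore find two points at which the crack can be crossed cleanly at all scales.

Second, the lips may interpenetrate along the chord. Minimizing the elastic energy at fixed opened volume removes this defect on average only. However, pointwise interpenetration can then occur only if the jump is almost tangential. In that case the slip is large compared with the oscillation of the jump, and a very slight bending of the chord restores the constraint at a negligible cost.

We use four constants $\tau\gg\eta\gg\e\gg\e_0$, chosen in this order, and a bound $L\ge1$. The constants $C$ do not depend on them. ``For $r$ small'' means for $r$ below a threshold that depends on all five.

A ball $B_r(x)\subset\Omega$ with $x\in\Gamma$ is \emph{flat}, with \emph{values} $c^\pm\in\R^2$, if for some unit vector $\nu$
\begin{gather}
\Gamma\cap B_r(x)\subset\{x':|(x'-x)\cdot\nu|\le\e r\},\label{F1}\\
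b(B_r(x))\le\e_0r,\qquad\H(\Gamma\cap B_r(x))\le(2+\e_0)r,\label{F2}\\
|u-c^\pm|\le r^{1/3}\quad\text{in }B_{r/8}(x\pm r\nu/2).\label{F3}
\end{gather}

\begin{proposition}\label{prop}
One can choose $\tau\le1/4$, $\e\le\tau/400$ and $\e_0$ so that the following holds for every $L$ and for $r$ small. Let $B_r(x)$ be flat, with $|c^\pm|\le L$ and $|c^+-c^-|\ge1/L$. Set
\[
\Delta:=\tau^{3/2}b(B_r(x))+Cr^{5/4}.
\]
\begin{itemize}
\item[(a)] Every point of $(x+\nu^\perp)\cap\overline B_{r/2}(x)$ lies within $\tau r/400$ of $\Gamma$.
\item[(b)] For every $y\in\Gamma\cap B_{r/32}(x)$, the ball $B_{\tau r}(y)$ is flat, with values within $Cr^{1/3}$ of $c^\pm$. Moreover,
\[
b(B_{\tau r}(y))\le\Delta,\qquad\H(\Gamma\cap B_s(y))\le2s+\Delta\quad\text{for all }s\le\tau r .
\]
\end{itemize}
\end{proposition}

The proof takes up the next three subsections.

\subsection{A flatness lemma}

\begin{lemma}\label{lem:flat}
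For each $\delta\in(0,1/8)$ there is $\theta(\delta)>0$ with the following property. Let $Z=(-s,s)^2\subset\Omega$ in some orthonormal coordinates, with $s\le r_0$. Let $c^\pm\in\R^2$ and $d:=|c^+-c^-|$. Assume that, with $\theta=\theta(\delta)$,
\[
\Gamma\cap Z\subset\{|x_2|\le s/8\},\qquad m(Z)\le(2+\theta)s,\qquad s\le\theta d^2,
\]
and that $|u-c^\pm|\le\theta d$ in $B_{s/8}(\pm se_2/2)$. Then, for some $h$,
\[
\Gamma\cap Z\cap\{|x_1|\le s/2\}\subset\{|x_2-h|\le\delta s/2\}.
\]
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for local minimizers $u_k$ with $\theta_k\to0$. On $Z_1=(-1,1)^2$ set
\[
\hat u_k(x):=\frac{u_k(s_kx)-c_k^+}{\sqrt{\theta_k}\,d_k}.
\]
The strains $\E(\hat u_k)$ are bounded in $L^2$, and $\H(J_{\hat u_k})\le2+\theta_k$. Moreover $\hat u_k\to0$ in $B_{1/8}(e_2/2)$, while $|\hat u_k|\to\infty$ in $B_{1/8}(-e_2/2)$. Let $A$ be given by Proposition~\ref{th:CC}. That result can be applied in any rectangle $U\subset Z_1$, so
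\begin{equation}\label{locsc}
\H(\partial^*A\cap U)\le\liminf_k\H(J_{\hat u_k}\cap U).
\end{equation}
Hence $A$ has no boundary in $\{|x_2|>1/8\}$. Up to null sets, it contains $\{x_2<-1/8\}$ and misses $\{x_2>1/8\}$. It follows that $2\le|D_2\chi_A|(Z_1)\le|D\chi_A|(Z_1)\le2$. This forces $A=\{x_2<h\}$ for some $|h|\le1/8$.

Now take $U=Z_1\cap\{|x_2-h|<\delta/4\}$ in \eqref{locsc}. We find $m_k(s_k(Z_1\setminus U))=o(s_k)$. Lemma~\ref{lem:clear}, applied in balls of radius $\delta s_k/4$, gives the conclusion for large $k$. This is a contradiction.
\end{proof}

\subsection{Two clean crossings}
Let $B_r(x)$ be as in Proposition~\ref{prop}, and put
\[
O^\pm:=\{x'\in\overline B_{(1-\e)r}(x):\ \pm(x'-x)\cdot\nu\ge2\e r\}.
\]
By \eqref{interior} and \eqref{F1}--\eqref{F3}, there are rigid motions $\hat a^\pm$ such that, for $r$ small,
\begin{equation}\label{outer}
|u-\hat a^\pm|\le C(\e)\sqrt r,\quad|\nabla\hat a^\pm|\le Cr^{-2/3},\quad|u-c^\pm|\le Cr^{1/3}\qquad\text{in }O^\pm .
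\end{equation}

We shall twice use the following observation. For $\delta$ small, one of the two vectors $\xi=(\pm\sin\delta,\cos\delta)$ satisfies $|(c^+-c^-)\cdot\xi|\ge\delta/(2L)$. Let $I$ be a segment of direction $\xi$ and length at most $2r$ that misses $\Gamma$. Suppose that $u$ is within $Cr^{1/3}$ of $c^+$ at one end of $I$, and of $c^-$ at the other. If $\delta\ge r^{1/4}$ and $r$ is small, then $|\int_I\E(u)\xi\cdot\xi|\ge\delta/(4L)$. Hence
\begin{equation}\label{slice}
\int_I|\E(u)|^2d\H\ge\frac{\delta^2}{CL^2r}.
\end{equation}
By \eqref{F2} and Fubini's theorem, the lines that carry such segments inside $B_r(x)$ form a bundle of width at most $CL^2r^2/\delta^2$.

\begin{lemma}\label{lem:cross}
Let $\e$ be small in terms of $\eta$, let $2\e_0\le\e$, and let $r$ be small. Then \textup{(a)} holds. Moreover, there are $\rho\in(r/4,r/3)$ and orthonormal coordinates, with origin within $r/100$ of $x$ and with $|e_2-\nu|\le\eta$, such that the sets
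\[
Q:=(-\rho,\rho)^2,\qquad R:=\{|x_2|\le8\eta(\rho-|x_1|)\}
\]
satisfy
\begin{equation}\label{clean}
\Gamma\cap\overline Q\subset R,\qquad|u-c^\pm|\le Cr^{1/3}\ \text{ on }\partial Q\cap\{\pm x_2>0\}.
\end{equation}
\end{lemma}

\begin{proof}
Take $x$ as the origin. By the observation above with $\delta=\e$, we can choose the vertical direction at an angle $\e$ from $\nu$ so that the following holds. The vertical projection $G$ of $\Gamma\cap B_r$ covers $(-(1-4\e)r,(1-4\e)r)$, up to a set of measure $CL^2r^2/\e^2\le\e r$. Since $\Gamma\cap B_r\subset\{|x_2|\le2\e r\}$, this proves (a).

Let $\mu$ be the vertical projection of the restriction of $m$ to $B_r$. Then $\mu-\chi_G\,dt$ is a nonnegative measure, of mass at most $10\e r$. Put $\theta=\theta(\eta)$ and $s_0=r/100$. If $\e/\theta$ is small, the Hardy--Littlewood maximal inequality provides $t^+\in(r/4,r/4+s_0)$ and $t^-\in(-r/4-s_0,-r/4)$ such that, for $t=t^\pm$,
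\begin{equation}\label{maxf}
m(B_r\cap\{|x_1-t|<s\})\le(2+\theta)s\qquad\text{for all }s>0 .
\end{equation}

Fix such a $t$ and let $s_j=2^{-j}s_0$. We construct heights $h_j$, with $h_0=0$ and $|h_{j+1}-h_j|\le\eta s_j$, such that
\begin{equation}\label{descent}
\Gamma\cap B_r\cap\{|x_1-t|<s_j\}\subset\{|x_2-h_j|\le\eta s_j\}.
\end{equation}
This holds for $j=0$ because $2\e r\le\eta s_0$. Suppose that it holds up to the index $j$. For $i\le j$, consider the nested squares $Z_i:=(t,h_i)+(-s_i,s_i)^2$ and the rectangles
\[
V_i^\pm:=\{|x_1-t|\le s_i/2,\ \ s_i/8\le\pm(x_2-h_i)\le3s_i/4\}.
\]
We apply \eqref{interior} in $Z_i\cap\{\pm(x_2-h_i)>s_i/16\}$ and use \eqref{maxf}. This gives rigid motions $a_i^\pm$ with $|u-a_i^\pm|\le C\sqrt{s_i}$ in $V_i^\pm$. Consecutive rectangles share a ball of radius comparable to $s_i$, so $|a_{i+1}^\pm-a_i^\pm|\le C\sqrt{s_i}$ in all of $Z_i$. Since $V_0^\pm\subset O^\pm$, we have $|a_0^\pm-c^\pm|\le Cr^{1/3}$ in $Z_0$. Summing over $i$,
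\begin{equation}\label{cone}
|u-c^\pm|\le Cr^{1/3}\quad\text{in }V_j^\pm,
\end{equation}
with $C$ independent of $j$. For $r$ small, Lemma~\ref{lem:flat} therefore applies in $Z_j$ with $\delta=\eta$. We let $h_{j+1}$ be the resulting height, projected onto $[h_j-\eta s_j,h_j+\eta s_j]$. This completes the induction.

The heights converge to some $h$ with $|h-h_j|\le2\eta s_j$. By \eqref{descent} and \eqref{F1},
\[
\Gamma\cap B_r\subset\{|x_2-h|\le6\eta|x_1-t|\}.
\]
By \eqref{cone}, $|u-c^\pm|\le Cr^{1/3}$ in the truncated cones $\{|x_1-t|<\pm(x_2-h)\le s_0/2\}$.

We have thus found two points $(t^\pm,h^\pm)$, and the segment between them has slope at most $\eta/10$. Choose coordinates in which these points become $(\pm\rho,0)$. Then $\Gamma\cap\overline Q\subset R$. Every other point of $\partial Q$ lies in one of the truncated cones or in $O^\pm$. This proves \eqref{clean}.
\end{proof}

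\subsection{The comparison argument}
We work in the coordinates of Lemma~\ref{lem:cross}, and write
\[
p^\pm:=(\pm\rho,0),\qquad S:=(-\rho,\rho)\times\{0\},\qquad Q^\pm:=Q\cap\{\pm x_2>0\}.
\]
We also set $M:=b(B_r(x))+r^{5/4}$, so that $r^{5/4}\le M\le r$.

\smallskip
\emph{Step 1: the length from below.} For $-\rho\le\alpha<\beta\le\rho$ we claim that
\begin{equation}\label{holes}
\H(\Gamma\cap Q\cap\{\alpha<x_1<\beta\})\ge\beta-\alpha-Cr^{5/4}.
\end{equation}
Use \eqref{slice} with $\delta=r^{1/4}$, for the segments that join the bottom of $Q$ to its top and pass through $(t,0)$, where $\alpha+2\delta\rho<t<\beta-2\delta\rho$. These segments stay in the strip. They all meet $\Gamma$, except for a set of $t$ of measure at most $CL^2r^{3/2}$. Projecting along $\xi$ gives \eqref{holes}.

\smallskip
\emph{Step 2: the opened volume.} The sets $D^\pm:=Q^\pm\setminus R$ miss $\Gamma$ and are star-shaped with respect to $B_{\rho/4}(\pm\rho e_2/2)$. Korn's inequality holds there with a constant independent of $\eta$. Thus $u=a^\pm+w^\pm$ in $D^\pm$, with $a^\pm$ rigid and
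\[
\int_{D^\pm}\big(|\nabla w^\pm|^2+r^{-2}|w^\pm|^2\big)dx\le CM .
\]
By \eqref{outer}, $|a^\pm-c^\pm|\le Cr^{1/3}$ in $Q$. By \eqref{clean}, it follows that $|w^\pm|\le Cr^{1/3}$ on $\partial Q^\pm\setminus\overline S$. We write
\[
\zeta:=a^+-a^-=\zeta(0)+\omega_0(-x_2,x_1),\qquad|\omega_0|\le Cr^{-2/3}.
\]
The map
\[
\Phi(x):=\big(x_1,\ x_2\pm8\eta(\rho-|x_1|)(1-|x_2|/\rho)\big)
\]
sends $Q^\pm$ onto $D^\pm$, fixes $\partial Q$, and satisfies $|\nabla\Phi-I|\le C\eta$. For $\tilde w^\pm:=w^\pm\circ\Phi$ we get
\begin{equation}\label{wtilde}
\sum_\pm\int_{Q^\pm}W(\E(\tilde w^\pm))\,dx\le\int_{Q\setminus R}W(\E(u))\,dx+C\eta M .
\end{equation}

Points have zero capacity in the plane. So there are Lipschitz functions $0\le\phi_k\le1$, vanishing near $p^\pm$, such that $\phi_k\to1$ away from $p^\pm$ and $\|\nabla\phi_k\|_{L^2}\to0$. Near $\partial Q\setminus\{p^\pm\}$ the field $u$ is $C^1$. The constraint therefore gives
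\[
\int_{\partial Q}\phi_k\,u\cdot n\,d\H-\int_Qu\cdot\nabla\phi_k\,dx\ge\int_Q\phi_k\Tr\E(u)\,dx,
\]
where $n$ is the outer normal. Since $u\in L^2$, we obtain $\int_{\partial Q}u\cdot n\ge\int_Q\Tr\E(u)$ in the limit. Now apply the divergence theorem to $a^\pm+\tilde w^\pm$ in $Q^\pm$, and use $|R|\le C\eta r^2$:
\begin{equation}\label{volume}
\int_S(\zeta+[\tilde w])\cdot e_2\,dx_1\ge\int_Q\Tr\E(u)\,dx-\sum_\pm\int_{Q^\pm}\Div\tilde w^\pm dx\ge-Cr\sqrt{\eta M}.
\end{equation}

\smallskip
\emph{Step 3: relaxation at fixed volume.} Let $z^\pm$ minimize $\int_{Q^\pm}W(\E(z))\,dx$ under the conditions
\[
z=\tilde w^\pm\ \text{ on }\partial Q^\pm\setminus\overline S,\qquad\int_S(z-\tilde w^\pm)\cdot e_2\,dx_1=0 .
\]
By Korn's inequality, $\int_{Q^\pm}(|\nabla z^\pm|^2+r^{-2}|z^\pm|^2)dx\le CM$. By orthogonality,
\begin{equation}\label{orth}
\int_{Q^\pm}W(\E(\tilde w^\pm))\,dx=\int_{Q^\pm}W(\E(z^\pm))\,dx+\int_{Q^\pm}W(\E(\tilde w^\pm-z^\pm))\,dx .
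\end{equation}
The field $z^\pm$ solves the homogeneous equilibrium equations, with a constant normal traction on $S$. Fix $\phi\in C_c^\infty((-1,1)^2)$ with $\int\phi(t,0)\,dt=1$. Testing with $\phi(x/\rho)e_2$ shows that this traction is at most $C\sqrt M/r$. Regularity up to a flat boundary then gives
\begin{equation}\label{zreg}
\sup_{Q^\pm\cap B_{\rho/2}}|\E(z^\pm)|^2\le CM/r^2 .
\end{equation}

We open the lips a little more. Set $\hat z^-:=z^-$ and $\hat z^+:=z^++C_1\sqrt{\eta M}\,\phi(x/\rho)e_2$. By \eqref{volume}, we can fix $C_1\le C$ so that
\[
\int_S(\zeta+[\hat z])\cdot e_2\,dx_1\ge2\rho\sqrt{\eta M}.
\]
This raises the elastic energy by at most $C\sqrt\eta M$.

Next we truncate. There are at least $|\log r|/C$ dyadic numbers $\Lambda$ between $Cr^{1/3}$ and $r^{1/4}$. For one of them,
\[
\sum_\pm\int_{\{\Lambda<|\hat z^\pm|<2\Lambda\}}|\nabla\hat z^\pm|^2dx\le\frac{CM}{|\log r|}.
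\]
Put $y^\pm:=\hat z^\pm\min\{1,(2-|\hat z^\pm|/\Lambda)^+\}$. This does not change the values on $\partial Q$. By the trace inequality,
\[
\int_S|y^\pm-\hat z^\pm|\,dx_1\le\Lambda^{-1}\int_S|\hat z^\pm|^2dx_1\le Cr^{1/6}\,r\sqrt M .
\]
Let $q=(q_1,q_2):=\zeta+[y]$ on $S$. For $r$ small we have obtained
\begin{gather}
|y^\pm|\le2r^{1/4},\qquad\int_{Q^\pm}|\nabla y^\pm|^2dx\le CM,\qquad\int_S|y^\pm|\,dx_1\le Cr\sqrt M,\label{y1}\\
\sum_\pm\int_{Q^\pm}W(\E(y^\pm))\,dx\le\sum_\pm\int_{Q^\pm}W(\E(z^\pm))\,dx+C\sqrt\eta M,\label{y2}\\
\int_Sq_2\,dx_1\ge\rho\sqrt{\eta M},\qquad|q-(c^+-c^-)|\le Cr^{1/4}.\label{y3}
\end{gather}

\smallskip
\emph{Step 4: bending the chord.} We construct a Lipschitz function $\psi$ on $[-\rho,\rho]$ such that
\begin{equation}\label{psi}
\psi(\pm\rho)=0,\qquad|\psi'|\le CLr^{1/4},\qquad q_2-\psi'(q_1-\omega_0\psi)\ge0\ \text{ a.e.}
\end{equation}
If $q_2\ge0$ a.e., we take $\psi=0$. Otherwise $q_2$ takes both signs, so $|q_2|\le Cr^{1/4}$ by \eqref{y3}. Since $|c^+-c^-|\ge1/L$, the slip $q_1$ then has constant sign and $|q_1|\ge1/(2L)$. Define
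\[
\lambda:=\frac{\int_Sq_2/q_1\,dx_1}{\int_S1/q_1\,dx_1},\qquad\psi(t):=\int_{-\rho}^t\frac{q_2-\lambda}{q_1}\,dx_1 .
\]
As $\lambda$ is a weighted average of $q_2$, the first two conditions in \eqref{psi} hold. Now integrate the identity $\lambda=q_2-\psi'q_1$ over $S$. Since $\zeta_1$ is constant on $S$ and $\int\psi'=0$, \eqref{y1} and \eqref{y3} give
\[
2\rho\lambda=\int_Sq_2\,dx_1-\int_S\psi'[y_1]\,dx_1\ge\rho\sqrt{\eta M}-CLr^{1/4}\,r\sqrt M .
\]
Hence $\lambda\ge\frac14\sqrt\eta\,r^{5/8}$ for $r$ small. On the other hand, $|\omega_0\psi\psi'|\le CL^2r^{5/6}$. Therefore
\[
q_2-\psi'(q_1-\omega_0\psi)=\lambda+\omega_0\psi\psi'\ge0,
\]
and \eqref{psi} is proved.

The map $\Psi(x):=(x_1,x_2+\psi(x_1)(1-|x_2|/\rho))$ is bi-Lipschitz on $Q$, fixes $\partial Q$, and satisfies $|\nabla\Psi-I|\le CLr^{1/4}$. Our competitor is
\[
v:=a^\pm+y^\pm\circ\Psi^{-1}\ \text{ in }\Psi(Q^\pm),\qquad v:=u\ \text{ in }\Omega\setminus Q .
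\]
It is $H^1$ near every point of $\partial Q\setminus\{p^\pm\}$. Inside $Q$ it jumps only on the graph of $\psi$, where $[v]=(q_1-\omega_0\psi,q_2)$. By \eqref{psi}, $[v]\cdot(-\psi',1)\ge0$. So $\Div v\ge\Tr\E(v)$ in $\Omega\setminus\{p^\pm\}$. Since $v\in L^2$, the cutoffs $\phi_k$ extend this inequality to $\Omega$. Thus $v\in\A(\Omega)$.

\smallskip
\emph{Step 5: conclusion.} The graph of $\psi$ has length at most $2\rho+CL^2r^{3/2}$. Composition with $\Psi^{-1}$ changes the elastic energy of $y^\pm$ by at most $CLr^{1/4}M$. Finally $|v|\le L+1$ in $Q$. We combine $F(u)\le F(v)$ with \eqref{wtilde}, \eqref{orth} and \eqref{y2}. For $r$ small this gives
\begin{multline}\label{key}
\int_RW(\E(u))\,dx+\sum_\pm\int_{Q^\pm}W(\E(\tilde w^\pm-z^\pm))\,dx+\frac\kappa2\int_Q|u-g|^2dx\\
+\H(\Gamma\cap Q)-2\rho\le C\sqrt\eta M .
\end{multline}
By \eqref{holes}, each of the three integral terms is at most $C\sqrt\eta M+Cr^{5/4}$.

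Let $y\in\Gamma\cap B_{r/32}(x)$. For $\eta\ll\tau\ll1$ we have
\[
\Phi^{-1}(D^\pm\cap B_{3\tau r}(y))\subset B_{4\tau r}(y)\subset B_{\rho/2}.
\]
Thus \eqref{zreg} and \eqref{key} imply
\begin{equation}\label{dec1}
b(B_{3\tau r}(y))\le C(\tau^2+\sqrt\eta)M+Cr^{5/4}.
\end{equation}
Next we subtract from \eqref{key} the bound \eqref{holes} for the two parts of $Q$ that lie outside the strip $\{|x_1-y_1|<s\}$. For $s\le2\tau r$ this gives
\begin{equation}\label{dec2}
\H(\Gamma\cap Q\cap\{|x_1-y_1|<s\})\le2s+C\sqrt\eta M+Cr^{5/4}.
\end{equation}
Choose $\tau$, then $\eta$, so that $C(\tau^2+\sqrt\eta)\le\tau^{3/2}$. This proves the two estimates in (b). Since $\Delta\le\e_0\tau r$ for $r$ small, it also proves \eqref{F2} for $B_{\tau r}(y)$.

For \eqref{F1}, we apply Lemma~\ref{lem:flat} with $\delta=\e/2$ in the square $Z$ of center $y$ and half-side $s=2\tau r$. By \eqref{dec1} and \eqref{dec2}, $m(Z)\le(2+\e_0)s$. This is sufficient if $\e_0\le\theta(\e/2)$. The other hypotheses follow from \eqref{clean} and \eqref{outer}, because $\e\ll\eta\ll\tau$. As $y\in\Gamma$, the lemma gives $\Gamma\cap B_{\tau r}(y)\subset\{|x_2-y_2|\le\e\tau r\}$.

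Finally, the balls $B_{\tau r/8}(y\pm\tau re_2/2)$ lie in $O^\pm$. By \eqref{outer}, the oscillation of $u$ on each of them is at most
\[
C\tau r^{1/3}+C(\e)\sqrt r\le(\tau r)^{1/3},
\]
provided that $\tau$ was chosen small enough and that $r$ is small. Taking as new values those of $u$ at the two centers, we obtain \eqref{F3}. Proposition~\ref{prop} is proved.\qed

\subsection{Iteration}\label{sec:iter}
At $\H$-a.e.\ $x\in\Gamma$ the following properties hold. The field $u$ has distinct one-sided approximate limits $u^\pm(x)$. We have $b(B_r(x))=o(r)$. The rescalings of $\H$ restricted to $\Gamma$ converge to the length measure on the line $\nu(x)^\perp$. Fix such a point.

For all small $r$, \eqref{F2} holds, and \eqref{F1} follows from Lemma~\ref{lem:clear}. To check \eqref{F3}, let $r_j=2^{-j}r_1$ with $r_1$ small. By \eqref{interior}, there are rigid motions $a_j^\pm$ with $|u-a_j^\pm|\le C\sqrt{r_j}$ on the sets
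\[
V_j^\pm:=\{x'\in\overline B_{3r_j/4}(x):\ \pm(x'-x)\cdot\nu(x)\ge r_j/8\}.
\]
Consecutive sets overlap, so $|\nabla a^\pm_{j+1}-\nabla a^\pm_j|\le Cr_j^{-1/2}$. Hence $|\nabla a_j^\pm|\le C_xr_j^{-1/2}$, and $u$ oscillates by at most $C_x\sqrt{r_j}$ on $V_j^\pm$. Summing the oscillations gives $|u-u^\pm(x)|\le C_x\sqrt{r_j}$ on $V_j^\pm$. Thus $B_{r_j}(x)$ is flat, with values $u^\pm(x)$, for all large $j$.

Choose $L$ with $|u^\pm(x)|\le L/2$ and $|[u](x)|\ge2/L$. Let $B_r(x)$ be flat with these values and with $r$ very small. Proposition~\ref{prop} can then be iterated, because the values change in total by at most $C\sum_j(\tau^jr)^{1/3}$. So $B_{\tau^jr}(y)$ is flat for every $y\in\Gamma\cap B_{r/32}(x)$ and every $j\ge1$. Since $3/2>5/4$, the estimates in (b) give a constant $C_0$ such that
\begin{equation}\label{morrey}
b(B_s(y))\le C_0s^{5/4},\qquad\H(\Gamma\cap B_s(y))\le2s+C_0s^{5/4}
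\end{equation}
for these $y$ and all small $s$. By \eqref{F1}, (a) and \eqref{morrey}, Lemma~\ref{lem:curve} of the Appendix applies. Hence $\Gamma$ is a $C^{1,1/8}$ graph near $x$.

From here on, constants may depend on $u$ and $x$. Let $d:=\dist(\cdot,\Gamma)$. By \eqref{interior} and \eqref{morrey}, the oscillation of $\nabla u$ on $B_{d(x')/2}(x')$ is at most $Cd(x')^{-3/8}$. We sum along a chain of such balls that moves away from the graph, and find
\begin{equation}\label{grad}
|\nabla u|\le Cd^{-3/8}\qquad\text{near }x .
\end{equation}
In particular $u$ is $H^1$ and $C^{0,5/8}$ up to $\Gamma$ on either side. The jump is continuous, so $[u]\ne0$ near $x$, and $[u]\cdot\nu\ge0$ because $u\in\A(\Omega)$.

We let $\Sigma$ be the set of points of $\Gamma$ that have no neighborhood with these properties. It is relatively closed, and $\H(\Sigma)=0$.

\section{The contact law}\label{sec:contact}

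Fix a point of $\Gamma\setminus\Sigma$ as the origin. We choose the axes, close to the tangent and the normal, so that $[u_1]>0$ there. This is possible because $[u]\ne0$. In a small rectangle $Z=I\times(-\delta,\delta)$, the crack is the graph of some $\varphi\in C^{1,1/8}(I)$ with $|\varphi|\le\delta/4$, and $[u_1]$ is bounded away from zero. We view functions on $\Gamma$ as functions of $x_1$, and set
\[
n:=(-\varphi',1),\qquad N(t):=\frac t{\sqrt{1+t^2}} .
\]

Let $\chi\in C_c^\infty(-\delta,\delta)$ equal $1$ on $[-\delta/2,\delta/2]$. Let $\psi$ be Lipschitz with compact support in $I$. Let $\phi$ coincide, on each side of $\Gamma$, with a field in $C^1_c(Z;\R^2)$. We consider the variations
\[
v_t:=(u+t\phi)\circ\big(\textup{id}+t\psi(x_1)\chi(x_2)e_2\big)^{-1}.
\]
The field $v_t$ jumps on the graph of $\varphi+t\psi$. It is admissible if
\begin{equation}\label{adm}
[u]\cdot n+t\big([\phi]\cdot n-[u_1]\psi'\big)-t^2\psi'[\phi_1]\ge0\quad\text{a.e.\ in }I .
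\end{equation}
Introduce
\[
\ell(\phi):=\int_Z\big(\sigma:\E(\phi)+\kappa(u-g)\cdot\phi\big)dx,\qquad Y:=\sigma\,\partial_2u-W(\E(u))\,e_2 .
\]
A change of variables gives
\[
\frac d{dt}\Big|_{t=0}F(v_t)=\ell(\phi)+\int_I\big(N(\varphi')\psi'+A\psi'+B\psi\big)dx_1,
\]
where $A:=-\int\chi Y_1\,dx_2$ and
\[
B:=-\int\big(\chi'Y_2+\kappa\chi(u-g)\cdot\partial_2u\big)dx_2-\frac\kappa2\big[|u-g|^2\big].
\]
By \eqref{grad}, $B$ is bounded and $|Y|\le Cd^{-3/4}$. Interior estimates also give
\[
|Y(x)-Y(x')|\le Cd(x)^{-5/4}|x-x'|^{1/2}\qquad\text{for }|x-x'|\le d(x)/4 .
\]
To compare $A(x_1)$ with $A(x_1')$, we split the integral at a distance $C|x_1-x_1'|$ from the graph. This shows that $A\in C^{0,1/4}$.

Let $T:=-A+\int_0^{x_1}B+c$, with a constant $c$ to be chosen, and put
\[
P:=\frac{T-N(\varphi')}{[u_1]}\in C^{0,1/8}(I).
\]
The derivative above is then equal to $\ell(\phi)-\int_IP[u_1]\psi'\,dx_1$. Fix a field $\phi_0$ with $\int_I[\phi_0]\cdot n/[u_1]\,dx_1=1$. We choose $c$ so that $\ell(\phi_0)=\int_IP[\phi_0]\cdot n\,dx_1$.

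Now take any $\phi$, and any bounded $f$ with compact support in $I$ such that $f\ge-[u]\cdot n$. Let $I'\subset I$ be a compact interval that contains the supports of $[\phi]$ and $[\phi_0]$. For $\alpha>0$, put $f_\alpha:=f+\alpha\chi_{I'}$. There is a number $\lambda$ for which
\[
\psi':=\frac{[\phi+\lambda\phi_0]\cdot n-f_\alpha}{[u_1]}
\]
has zero integral. The pair $(\phi+\lambda\phi_0,\psi)$ satisfies \eqref{adm} for small $t>0$. We use minimality and let $\alpha\to0$:
\[
\ell(\phi)-\int_IP[\phi]\cdot n\,dx_1+\int_IPf\,dx_1\ge0 .
\]
Since $\phi$ and $f$ are arbitrary, we conclude that
\begin{equation}\label{EL}
\ell(\phi)=\int_\Gamma P[\phi]\cdot\nu\,d\H,\qquad P\ge0,\qquad P\,[u]\cdot\nu=0 .
\end{equation}

The first relation is the weak form of $\sigma^\pm\nu=-P\nu$. The boundary is $C^{1,1/8}$, the traction is $C^{0,1/8}$ and the body force is bounded. By the Schauder estimates for the traction problem, $u$ is $C^{1,1/8}$ up to $\Gamma$ from either side.

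In particular $Y$ is continuous up to $\Gamma$. On each side, $\Div Y=\kappa(u-g)\cdot\partial_2u$ is bounded. Integrating by parts on both sides, we find $|\int_IA\psi'\,dx_1|\le C\|\psi\|_{L^1}$, after shrinking $I$ if necessary. So $A$ and $T$ are Lipschitz. The jump $[u]$ is Lipschitz as well.

Finally, $P\ge0$ means $N(\varphi')\le T$, while $[u]\cdot n\ge0$ means $\varphi'\le[u_2]/[u_1]$. By \eqref{EL}, at each point one of these two inequalities is an equality. Therefore
\[
N(\varphi')=\min\Big\{T,\ N\Big(\frac{[u_2]}{[u_1]}\Big)\Big\},\qquad P=\frac1{[u_1]}\Big(T-N\Big(\frac{[u_2]}{[u_1]}\Big)\Big)^+ .
\]
It follows that $\varphi'$ and $P$ are Lipschitz. A last application of the Schauder estimates shows that $u$ is $C^{1,\beta}$ up to $\Gamma$ for every $\beta<1$. The proof of Theorem~\ref{th:main} is complete.\qed

\appendix
\section{Flat sets of almost minimal length}

The following lemma combines the one-dimensional case of Reifenberg's construction with Campanato's criterion.

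\begin{lemma}\label{lem:curve}
Let $\Gamma$ be closed in a neighborhood of $x\in\Gamma$. Assume that for all $y\in\Gamma$ near $x$ and all sufficiently small $s$, uniformly in $y$:
\begin{itemize}
\item[(1)] there is a line $\ell\ni y$ such that, in $\overline B_s(y)$, every point of $\Gamma$ lies within $s/200$ of $\ell$ and every point of $\ell$ lies within $s/200$ of $\Gamma$;
\item[(2)] $\H(\Gamma\cap B_s(y))\le2s+C_0s^{5/4}$.
\end{itemize}
Then $\Gamma$ is a $C^{1,1/8}$ graph near $x$.
\end{lemma}

\begin{proof}
Let $y,z\in\Gamma$ be close to $x$. By (1), some point of $\Gamma$ lies within $|y-z|/100$ of their midpoint. Repeating this on each half, we obtain polygonal paths with sides at most $0.51^k|y-z|$. They converge uniformly to a path in $\Gamma$ from $y$ to $z$, which stays within $|y-z|/49$ of the segment $[y,z]$.

Fix $\delta$ small. By (1), there are a unit vector $e$ and points of $\Gamma$ within $\delta/200$ of $x\pm\delta e$. A path as above between these two points contains a simple arc $\Lambda$ with the same endpoints. This arc meets $B_{\delta/10}(x)$, and it has finite length by (2).

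We claim that $\Gamma\cap B_{\delta/10}(x)\subset\Lambda$. Otherwise, take $y\in\Gamma\cap B_{\delta/10}(x)$ at a distance $d\in(0,\delta/5]$ from $\Lambda$, and let $z\in\Lambda$ be a nearest point. The endpoints of $\Lambda$ lie outside $B_{2d}(z)$, so $\H(\Lambda\cap B_{2d}(z))\ge4d$. A path in $\Gamma$ from $y$ to $z$ adds a length at least $d$ inside $B_d(y)\subset B_{2d}(z)\setminus\Lambda$. Then (2) gives $d\le C_0(2d)^{5/4}$, which is false for $\delta$ small.

Parametrize $\Lambda$ by arc length as $\gamma$. For $\gamma(t)$ near $x$ and $l$ small, let $s:=\max_{[t,t+l]}|\gamma-\gamma(t)|\le l$. The ball $\overline B_s(\gamma(t))$ contains $\gamma([t,t+l])$ and $\gamma([t-s,t])$. By (2), $l\le s+C_0l^{5/4}$. The maximum is attained at a time not smaller than $t+s$, so
\[
|\gamma(t+l)-\gamma(t)|\ge s-(l-s)\ge l-2C_0l^{5/4}.
\]
Since $|\gamma'|=1$, the mean square oscillation of $\gamma'$ on $(t,t+l)$ equals
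\[
1-\frac{|\gamma(t+l)-\gamma(t)|^2}{l^2}\le4C_0l^{1/4}.
\]
By Campanato's criterion, $\gamma'\in C^{0,1/8}$. As $\Lambda$ is simple, it is a $C^{1,1/8}$ graph near $x$.
\end{proof}

\end{document}
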